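\documentclass[12pt,reqno]{article}
\usepackage[letterpaper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\def\eps{\varepsilon}\def\om{\omega}\def\Om{\Omega}\def\wh{\widehat}\def\wt{\widetilde}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bN{\mathbb N}\def\bP{\mathbb P}\def\bE{\mathbb E}
\def\cF{\mathscr F}\def\cG{\mathscr G}\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cL{\mathscr L}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\graph}{graph}\DeclareMathOperator{\dist}{dist}
\def\dimH{\dim_{\rm H}}\def\dimB{\underline{\dim}_{\rm B}}

\begin{document}
\title{A limit theorem for Fisher information\\ and the Hausdorff dimension of graphs in the Takagi class}
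\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Hausdorff dimension of the graph of every function in the Takagi class. It is given by an explicit formula in the coefficients and always equals the lower box dimension. In particular, if such a function has finite and nonzero $\Phi$-variation for some $\Phi$ that varies regularly with index $p$, then its graph has dimension $2-1/p$. The two dimensions still agree for any integer base and any piecewise smooth periodic profile in place of the tent map, and the formula also covers Lipschitz profiles that change from scale to scale. Both statements fail if each tent may carry its own sign. The proof rests on a limit theorem for the conditional Fisher information of Takagi-type series in a stationary environment.
\end{abstract}

\section{Introduction}

The roughness of a continuous trajectory $f:[0,1]\to\bR$ is commonly measured in two ways. Pathwise It\^o calculus \cite{Foellmer,ContPerkowski} uses the $p^{\text{th}}$ variation along a sequence of partitions. This is the case $\Phi(x)=x^p$ of the $\Phi$-variation, which for dyadic partitions reads
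\[
\langle f\rangle_1^\Phi:=\lim_{n\uparrow\infty}\sum_{k=0}^{2^n-1}\Phi\big(|f((k+1)2^{-n})-f(k2^{-n})|\big).
\]
Fractal geometry uses the Hausdorff dimension $\dimH\graph f$. For fractional Brownian motion, the two are linked by the identity $\dimH\graph f=2-1/p$. For a given deterministic function, the dimension is usually much harder to compute than the variation.

The standard testing ground for both notions is the Takagi class of Hata and Yamaguti \cite{HataYamaguti}. Its members are the functions
\begin{equation}\label{takagi}
f(t)=\sum_{m=0}^\infty\alpha_m\varphi(2^mt),\qquad\text{where }\varphi(t)=\dist(t,\bZ)\text{ and }\sum_m|\alpha_m|<\infty .
\end{equation}
Han, Schied, and Zhang \cite{HSZ} computed their $\Phi$-variation under a regular variation hypothesis on the coefficients and showed that a wide range of functions $\Phi$ occurs. The question of their Hausdorff dimension goes back to Besicovitch and Ursell \cite{BU}; see also \cite[Section 7.2]{AK}. The published answers that we know of concern two opposite situations.

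In the first, the frequencies that actually occur have ratios tending to infinity. This case was treated in \cite{BU} and, for rapidly decreasing amplitudes, by Bara\'nski \cite{Baranski}, who found that the Hausdorff and lower box dimensions coincide. In the second, $\alpha_m=a^m$ with $1/2<a<1$, so that the graph is self-affine. Ledrappier \cite{Ledrappier} obtained the dimension $2+\log_2a$ when the Bernoulli convolution with parameter $1/(2a)$ has dimension one. B\'ar\'any, Hochman, and Rapaport \cite{BHR} removed this condition. For Weierstrass-type functions, corresponding results are due to Shen \cite{Shen} and Ren and Shen \cite{RenShen}. Liu \cite{Liu} has recently treated analytic profiles in all real bases. His introduction also describes work of Iuzhakov on cosine series with arbitrary phases and of Li, Pan, Tong, and Xu on $C^r$ profiles, $r>1$, in integer bases. All results of this second group assume geometric amplitudes.

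In this paper, we answer the question for the whole Takagi class. We show that every nonzero function \eqref{takagi} satisfies
\begin{equation}\label{intro formula}
\dimH\graph f=\dimB\graph f=2+\liminf_{n\uparrow\infty}\frac1n\log_2\sum_{m=0}^\infty|\alpha_m|\,(1\wedge2^{m-n}),
\end{equation}
where $\dimB$ is the lower box dimension. Nothing is assumed beyond summability, and $f$ need not be H\"older continuous. It follows that the identity $\dimH\graph f=2-1/p$ holds throughout the class, and in particular for all functions \eqref{takagi} whose $\Phi$-variation was found in \cite{HSZ}. The first equality in \eqref{intro formula} extends to every integer base and every piecewise smooth profile, even if different terms of the series cancel. On the other hand, \eqref{intro formula} fails in Allaart's flexible class \cite{Allaart}, although the results of \cite{HSZ} hold there without change.

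Two difficulties have to be overcome. First, the frequencies are completely resonant, in that each phase $2^mt\bmod1$ determines all later ones, and the law of the slopes can be highly singular. We must nevertheless show that the values of $f$ are evenly spread at most scales. When the normalized coefficients form a stationary sequence, we do so by proving that a conditional Fisher information tends to zero. Second, a general sequence mixes geometric growth with long gaps, sudden jumps, and very slow decay. We therefore build a measure on the graph from three different kinds of blocks.

Several ideas are borrowed. Playing a surplus of entropy against exponential separation is the strategy of Hochman \cite{Hochman} and of \cite{BHR}, although we use neither an inverse theorem nor Ledrappier--Young theory. Measuring smoothness at one scale through the heat flow, and collecting small gains from many stages, is close to the work of Kittle \cite{Kittle} and to the variance summation of Kittle and Kogler \cite{KK}. The passage from single scales to entropy is a form of the local entropy averages of \cite{HochmanShmerkin}. Our tiling of the time axis is modeled on \cite{KW}.

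Section \ref{limit section} contains the limit theorem and its proof. The results on Hausdorff dimension are stated in Section \ref{dimension section} and proved in Section \ref{proofs section}.

\section{A limit theorem for conditional Fisher information}\label{limit section}

Fix an integer $b\ge2$. Let $\cL$ be the set of real $1$-periodic functions with mean zero and Lipschitz constant at most one. It is compact in the uniform norm. We write $\wh F(k)=\int_0^1F(t)e^{-2\pi ikt}\,dt$. A closed set $\cG\subset\cL$ is called \emph{non-cancelling} if there are $\kappa>0$ and a finite set $\cK\subset\bZ\setminus b\bZ$ such that every finite sum $F(t)=\sum_{m=0}^{\ell-1}a_m\phi_m(b^mt)$ with $a_m\in\bR$ and $\phi_m\in\cG$ satisfies
\begin{equation}\label{nc}
\sum_{m=0}^{\ell-1}\sum_{k\in\cK}z^m|\wh F(kb^m)|\ge\kappa\sum_{m=0}^{\ell-1}z^m|a_m|\qquad\text{for $z=1$ and $z=b$.}
\end{equation}
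For $b=2$, the centered tent map is an example, since all its even Fourier coefficients vanish. We fix a non-cancelling set $\cG$.

An \emph{environment} is a point $\xi=(u_m,\phi_m)_{m\in\bZ}$ of $\Xi:=([-1,1]\times\cG)^\bZ$. Let $\theta$ be the shift on $\Xi$, and let $Q$ be an ergodic invariant probability measure with
\begin{equation}\label{q def}
q:=-\int\log_b(1-|u_0|)\,dQ\in(0,1).
\end{equation}
We define
\[
A_0:=1,\qquad A_m=(1-|u_m|)A_{m+1},\qquad\alpha_m:=b^{-m}u_mA_{m+1},\qquad m\in\bZ.
\]
By the ergodic theorem, $A_n=b^{qn+o(|n|)}$ for $Q$-a.e.~$\xi$, and so $A_n=\sum_{m<n}b^m|\alpha_m|$. We also put
\begin{equation}\label{r om}
r_n:=b^{-n}A_n\qquad\text{and}\qquad\om_n:=r_n+\sum_{m\ge n}|\alpha_m|.
\end{equation}
Both are of the form $b^{-(1-q)n+o(n)}$ as $n\uparrow\infty$, and $r_{n-1}\le br_n$. The environment $\theta^n\xi$ has the coefficients $\alpha_{n+m}/r_n$.

Let $(X_j)_{j\in\bZ}$ be i.i.d.~uniform digits in $\{0,\dots,b-1\}$ under $\bP$, and let $\cF_n:=\sigma(X_j:j\le n)$. Define
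\[
U_m:=\sum_{j>m}X_jb^{m-j},\qquad U_{m,n}:=\sum_{m<j\le n}X_jb^{m-j},\qquad W_n:=\sum_{m\in\bZ}\alpha_m\big(\phi_m(U_m)-\phi_m(U_{m,n})\big).
\]
Then $|W_n|\le\om_n$, and $W_{n'}-W_n$ is $\cF_n$-measurable for $n'\le n$. One may think of $W_n$ as the increment of a Takagi-type series inside a $b$-adic interval of length $b^{-n}$.

For a bounded random variable $V$ and $r>0$, let $p$ be the density of $V+rZ$, where $Z$ is an independent standard normal variable. The scaled Fisher information is
\[
\cJ(V;r):=r^2\int\frac{(p')^2}p=\bE\big[\bE[Z\,|\,V+rZ]^2\big]\in[0,1].
\]
It is translation invariant and convex in the law of $V$. Let $\cJ_n(r)$ be its value for the conditional law of $W_n$ given $\cF_n$. Finally, let $H(V;r)$ be the Shannon entropy of $\lfloor V/r\rfloor$, with natural logarithms.

\begin{theorem}\label{limit thm}
The following hold for $Q$-a.e.~environment.
\begin{enumerate}
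\item[\rm(a)] For every $r>0$, we have $\cJ_n(r)\to0$ $\bP$-a.s.~as $n\downarrow-\infty$.
\item[\rm(b)] With the infimum taken over all $1$-Lipschitz functions $\psi:[0,1]\to\bR$,
\[
\liminf_{\ell\uparrow\infty}\frac1\ell\inf_\psi H\Big(\psi(U_0)+\sum_{m=0}^{\ell-1}\alpha_m\phi_m(b^mU_0);\,r_\ell\Big)\ge(1-q)\log b .
\]
\end{enumerate}
\end{theorem}

We prepare the proof with three lemmas. The first shows that mixing a law with a small approximate translate lowers $\cJ$, unless $\cJ$ is already small.

\begin{lemma}\label{fisher lemma}
Let $V_1,V_2$ be bounded random variables on a common probability space.
\begin{enumerate}
\item[\rm(a)] If $|V_1-V_2|\le\delta r$, then $|\cJ(V_1;r)-\cJ(V_2;r)|\le6\sqrt\delta$.
\item[\rm(b)] Let $V$ equal $V_1$ or $V_2$ according to an independent fair coin, and put $g:=\frac12\cJ(V_1;r)+\frac12\cJ(V_2;r)-\cJ(V;r)$. Suppose that $|V_2-V_1-d|\le\gamma|d|$ for constants $\gamma\in(0,1)$ and $0<|d|\le\gamma r$. Then, with a universal constant $C$,
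\[
\cJ(V_i;r)\le C\sqrt\gamma+\frac{2r}{|d|}\sqrt g,\qquad i=1,2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $r=1$. Let $p_i$ be the density of $V_i+Z$.

(a) We may assume $0<\delta\le1$. The first two derivatives of the normal density have $L^1$-norm at most one. Hence $\|p_1-p_2\|_1\le\delta$ and $\|p_1'-p_2'\|_1\le\delta$. Let $s$ be the truncation of $p_1'/p_1$ at $\pm R$, where $R=\delta^{-1/4}$. Since $\int(p_1'/p_1)^4p_1\le\bE[Z^4]=3$,
\[
\cJ(V_2;1)\ge\int(2sp_2'-s^2p_2)\ge\int(2sp_1'-s^2p_1)-3R^2\delta\ge\cJ(V_1;1)-\frac3{R^2}-3R^2\delta .
\]
Now use symmetry.

(b) Put $p_\pm:=(p_1\pm p_2)/2$ and $\varrho:=p_1p_2/(p_1+p_2)$. Direct computation gives
\[
g=\frac12\int\varrho\Big(\frac{p_1'}{p_1}-\frac{p_2'}{p_2}\Big)^2\qquad\text{and}\qquad\varrho\Big(\frac{p_1'}{p_1}-\frac{p_2'}{p_2}\Big)=p_-'-\frac{p_-p_+'}{p_+}.
\]
As $\int\varrho\le1/2$, the Cauchy--Schwarz inequality yields $|\int p_-p_+'/p_+|\le\sqrt g$.

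We claim that $R:=p_--\frac d2p_+'$ satisfies $\int R^2/p_+\le C\gamma^2d^2$. By convexity of $(x,y)\mapsto x^2/y$ and translation invariance, it suffices to consider constants $V_1=-a$ and $V_2=a$ with $|2a-d|\le\gamma|d|$. In this case,
\[
\Big|\frac{R(y)}{p_+(y)}\Big|=\Big|ay-\tanh(ay)+\Big(\frac d2-a\Big)y-\frac{da}2\tanh(ay)\Big|\le2\gamma|d|(1+y^2),
\]
which proves the claim. Therefore,
\[
\frac{|d|}2\cJ(V;1)=\Big|\int\frac{(p_--R)p_+'}{p_+}\Big|\le\sqrt g+C\gamma|d| .
\]
Since $|V-V_i|\le2\gamma$, part (a) completes the proof.
\end{proof}

\begin{lemma}\label{matching lemma}
Let $(v_w)$ be a finite family of real numbers, and let $N_\rho(w):=\#\{w':|v_w-v_{w'}|\le\rho\}$. Join $w$ and $w'$ if $\rho<|v_w-v_{w'}|\le b\rho$. Let $\pi$ be the proportion of indices covered by a maximum matching of this graph. Then the average of $\log(N_{b\rho}(w)/N_\rho(w))$ over $w$ is at most $4b\sqrt\pi$.
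\end{lemma}

\begin{proof}
Fix $w'$. Covering $[v_{w'}-b\rho,v_{w'}+b\rho]$ by $2b$ intervals of length $\rho$ shows that
\begin{equation}\label{doubling}
\sum_{w:\,|v_w-v_{w'}|\le b\rho}\frac1{N_\rho(w)}\le2b.
\end{equation}
So $N_{b\rho}/N_\rho$ has average at most $2b$. By $\log x\le\sqrt x$ and the Cauchy--Schwarz inequality, the matched indices contribute at most $\sqrt{2b\pi}$. All neighbors of an unmatched index are matched. Using $\log x\le x-1$ and summing \eqref{doubling} over matched $w'$, we see that the unmatched indices contribute at most $2b\pi$.
\end{proof}

For $K\in\bN$, put $G_n(y):=\sum_{m=n}^{n+K-1}b^n\alpha_m\phi_m(b^{m-n}y)$. The case $z=b$ of \eqref{nc} gives the implication
\begin{equation}\label{window}
\kappa(A_{n+K}-A_n)\ge8K|\cK|A_n\quad\Longrightarrow\quad|\wh{G_n'}(\nu)|\ge8A_n\ \text{ for some }\nu=kb^i,\ k\in\cK,\ 0\le i<K.
\end{equation}
Note that such a frequency $\nu$ is not divisible by $b^K$.

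\begin{lemma}\label{separation lemma}
There is an integer $C_1\ge2$ such that, for $Q$-a.e.~$\xi$, the following event has $\bP$-probability tending to one as $k\uparrow\infty$: every nontrivial change of the digits $X_1,\dots,X_k$ changes $W_0$ by more than $r_{C_1k}$ in absolute value.
\end{lemma}

\begin{proof}
Since $q>0$, we can fix $K$ such that the hypothesis in \eqref{window} holds for $n=0$ with positive $Q$-probability. Put $y_j(u):=(j+u)b^{-K}$ for $0\le j<b^K$. Since $\sum_je^{-2\pi i\nu y_j(u)}=0$, the conclusion of \eqref{window} implies
\[
\int_0^1\max_j|G_0'(y_j(u))-G_0'(y_0(u))|\,du\ge8A_0 .
\]
Given $s>0$, call $n$ \emph{separating} if, for all $0<|h|\le s$, the set of difference quotients
\[
\frac{G_n(y_j(U_{n+K})+h)-G_n(y_j(U_{n+K}))}h,\qquad0\le j<b^K,
\]
has diameter at least $5A_n$. Lipschitz functions are differentiable almost everywhere, so we can fix $s$ such that $0$ is separating with positive $Q\otimes\bP$-probability. This product measure is ergodic, because $\bP$ is mixing. Hence the separating times have a positive deterministic frequency.

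Let $n_1$ be the largest separating time with $b^{n_1}\le s$. Let $n_{i+1}$ be the largest one not exceeding $n_i-K$. For fixed $\xi$, the event $\{n_i=n\}$ depends only on the digits $X_j$ with $j>n+K$. Choose an integer $C_2$ with $(1-b^{-K})^{C_2}\le b^{-2}$. Then choose an integer $C_3$ such that $\bP[n_{C_2k}\ge-C_3k]\to1$ for $Q$-a.e.~$\xi$.

A change of $X_1,\dots,X_k$ adds to $U_0$ a number $\tau\in b^{-k}\bZ$ with $0<|\tau|<1$. It adds $b^m\tau$ to each $U_m$ modulo one. Thus it adds $D_{-\infty}$ to $W_0$, where
\[
D_n:=\sum_{m\ge n}\alpha_m\big(\phi_m(U_m+b^m\tau)-\phi_m(U_m)\big).
\]
Fix $\tau$. We have $|D_{-\infty}-D_n|\le A_n|\tau|$. If $|D_{-\infty}|\le b^{-k}A_{-C_3k}$, it follows that $|D_n|\le2A_n|\tau|$ for all $n\ge-C_3k$. Moreover,
\[
D_n=D_{n+K}+\tau\,\frac{G_n(U_n+b^n\tau)-G_n(U_n)}{b^n\tau}.
\]
Given the digits beyond $n+K$, the variable $D_{n+K}$ is known and $U_n$ is uniform on the points $y_j(U_{n+K})$. On $\{n_i=n\}$, the conditional probability of $|D_n|\le2A_n|\tau|$ is therefore at most $1-b^{-K}$. Successive conditioning gives
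\[
\bP\big[|D_{-\infty}|\le b^{-k}A_{-C_3k},\ n_{C_2k}\ge-C_3k\big]\le b^{-2k}.
\]
There are fewer than $2b^k$ values of $\tau$. It remains to choose $C_1$ with $(1-q)C_1>1+qC_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit thm} {\rm(a)}]
By convexity and translation invariance, $(\cJ_n(r))_n$ is a bounded submartingale. As $n\downarrow-\infty$, it converges almost surely and in $L^1$. By Kolmogorov's zero-one law, its limit $j(r)$ depends only on $\xi$ and $r$. We must show that $j(r)=0$.

Let $N\in\bN$ and $n_0<n-N$, and fix the digits up to time $n_0$. Consider the words that can fill the positions $n_0+1,\dots,n-N$. Call two such words \emph{linked} if there is $d$ with $r_n\le|d|\le br_n$ such that, for every choice of the later digits, replacing one word by the other changes $W_{n_0}$ by a number within $r_n/N$ of $d$. Let $\pi(n_0,n,N)$ be the expected proportion of words covered by a maximum matching of linked pairs. We claim that there is $c>0$ such that, for all $N$,
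\begin{equation}\label{BN}
B_N:=\{\xi:\pi(n_0,0,N)\ge c\text{ for some }n_0<-N\}\qquad\text{satisfies}\qquad Q(B_N)\ge c/C_1.
\end{equation}

To see this, let $k$ be large. For $w\in\{0,\dots,b-1\}^k$, let $v_w$ be the value of $W_0$ with $(X_1,\dots,X_k)$ replaced by $w$. In the notation of Lemma \ref{matching lemma}, let $\Lambda_n$ be the expected average of $\log N_{r_n}(w)$, and let $\pi_n$ be the expectation of $\pi$ for $\rho=r_n$. Put $k':=\lceil(1+q)k\rceil$. All $v_w$ lie in $[-\om_0,\om_0]$, so Jensen's inequality gives
\[
\Lambda_{k'}\ge k\log b-\log(2\om_0/r_{k'}+1)=q^2k\log b-o(k).
\]
Lemma \ref{separation lemma} gives $\Lambda_{C_1k}=o(k)$, and Lemma \ref{matching lemma} gives $\Lambda_{n-1}-\Lambda_n\le4b\sqrt{\pi_n}$. Hence there is $c>0$, depending only on $b,q,C_1$, such that for large $k$ at least $ck$ integers $n\in(k',C_1k]$ satisfy $\pi_n\ge c$.

A difference $v_w-v_{w'}$ involves only the terms with $m<k$. Altering the digits beyond $n-N$ therefore changes it by at most $2A_kb^{N-n}=2b^N(A_k/A_n)r_n$. For large $k$ and all $n>k'$, this is at most $r_n/N$, and $n-N>k$. For each choice of the digits in $(-\infty,0]\cup(k,n-N]$, select later digits that make the matching of the $v_w$ largest. These matchings combine to a matching of linked words, so $\pi(0,n,N)\ge\pi_n$. Thus $\theta^n\xi\in B_N$ for at least $ck$ positive integers $n\le C_1k$. The ergodic theorem now yields \eqref{BN}.

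By \eqref{BN}, the set $\limsup_NB_N$ has positive measure. For $Q$-a.e.~$\xi$, it therefore contains $\theta^n\xi$ for infinitely many $n>0$. Given $r>0$ and $\gamma\in(0,1)$, fix such an $n$ with $br_n\le\gamma r$. For infinitely many $N\ge1/\gamma$, there is $n_0<n-N$ with $\pi(n_0,n,N)\ge c$. Choose a maximum matching in an $\cF_{n_0}$-measurable way, and let $E$ be the event that the actual word is matched. On $E$, let $g$ be the gain in Lemma \ref{fisher lemma} (b) for the two versions of $W_{n_0}$ given by this word and its partner, with the same random later digits. Put $g:=0$ off $E$. Convexity gives $\bE[g]\le\bE[\cJ_{n-N}(r)-\cJ_{n_0}(r)]$. Hence, by the lemma,
\[
\bE\big[\mathbf 1_E\,\cJ_{n-N}(r)\big]\le C\sqrt\gamma+\frac{2r}{r_n}\,\bE\big[\cJ_{n-N}(r)-\cJ_{n_0}(r)\big]^{1/2}.
\]
Since $\bP[E]\ge c$, sending $N\uparrow\infty$ gives $c\,j(r)\le C\sqrt\gamma$. As $\gamma$ was arbitrary, $j(r)=0$.
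\end{proof}

\begin{proof}[Proof of Theorem \ref{limit thm} {\rm(b)}]
Let $V:=\psi(U_0)+\sum_{m\ge0}\alpha_m\phi_m(U_m)$. Deleting the terms with $m\ge\ell$ changes $H(V;r_\ell)$ by at most $\log(2\om_\ell/r_\ell+3)=o(\ell)$. Let $h$ denote differential entropy. De Bruijn's identity \cite{Stam} states that $\frac d{ds}h(V+sZ)=\cJ(V;s)/s$. We have $h(V+Z)\ge h(Z)>0$, and conditioning on $\lfloor V/r\rfloor$ gives $h(V+rZ)\le H(V;r)+\log r+C$. For large $\ell$, it follows that
\begin{equation}\label{debruijn}
H(V;r_\ell)\ge-\log r_\ell-\int_{r_\ell}^1\cJ(V;s)\frac{ds}s-C\ge-\log r_\ell-\sum_{n=1}^\ell\int_{r_n}^{br_n}\cJ(V;s)\frac{ds}s-C.
\end{equation}
Fix $k$ and put $\Psi_k(\xi):=\int_1^b\bE[\cJ_{-k}(s)]\,ds/s$. For $n\ge k$, the difference $V-W_{n-k}$ is within $2b^{k-n}$ of an $\cF_{n-k}$-measurable variable. Convexity and Lemma \ref{fisher lemma} (a) give
\[
\int_{r_n}^{br_n}\cJ(V;s)\frac{ds}s\le\Psi_k(\theta^n\xi)+6(2b^k/A_n)^{1/2}\log b .
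\]
By the ergodic theorem, the sum in \eqref{debruijn} is at most $\ell\int\Psi_k\,dQ+o(\ell)$, uniformly in $\psi$. By (a) and dominated convergence, $\int\Psi_k\,dQ\to0$ as $k\uparrow\infty$.
\end{proof}

\section{Hausdorff dimension of graphs in the Takagi class}\label{dimension section}

From now on, $\{\alpha_m\}_{m\in\bN_0}$ is any absolutely summable real sequence that is not identically zero. We put $A_n:=\sum_{m=0}^{n-1}b^m|\alpha_m|$ and define $r_n$ and $\om_n$ by \eqref{r om}. Let
\[
D:=2+\liminf_{n\uparrow\infty}\frac1n\log_b\om_n=2+\liminf_{n\uparrow\infty}\frac1n\log_b\sum_{m=0}^\infty|\alpha_m|(1\wedge b^{m-n})\in[1,2].
\]
Our main result is the following.

\begin{theorem}\label{main thm}
Let $f(t)=\sum_{m=0}^\infty\alpha_m\phi_m(b^mt)$ for $t\in[0,1]$, where all $\phi_m$ belong to one non-cancelling set. Then
\[
\dimH\graph f=\dimB\graph f=D.
\]
The hypothesis holds for every sequence in $\cL$ such that
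\begin{equation}\label{dominant}
\inf_m\Big(|\wh\phi_m(1)|-\sum_{j\ge1}b^j|\wh\phi_m(b^j)|\Big)>0 .
\end{equation}
\end{theorem}

The tent map has $|\wh\varphi(k)|=(\pi k)^{-2}$ for odd $k$ and $\wh\varphi(k)=0$ for even $k\ne0$. After centering, its translates therefore satisfy \eqref{dominant} in every base, and \eqref{intro formula} follows. Likewise, the graph of $\sum_m\alpha_m\cos(2\pi b^mt+\vartheta_m)$ has dimension $D$ for all phases $\vartheta_m$.

We can now relate dimension and variation. As in \cite{HSZ}, let $s_n^2:=\sum_{m=0}^{n-1}\alpha_m^24^m$.

\begin{corollary}\label{variation cor}
Let $f$ be a nonzero function in the Takagi class \eqref{takagi}.
\begin{enumerate}
\item[\rm(a)] If $q:=\lim_n\frac1n\log_2s_n$ exists, then $\dimH\graph f=1+q$.
\item[\rm(b)] Suppose that $\Phi(0)=0$ and that $\Phi$ varies regularly at zero with index $p\ge1$. If $0<\langle f\rangle_1^\Phi<\infty$, then $\dimH\graph f=2-1/p$.
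\end{enumerate}
\end{corollary}

\begin{example}
Consider \eqref{takagi} and let $0<H<1$. If $|\alpha_m|=2^{-Hm}\sqrt{g(m)}$ for a regularly varying function $g$, as in the construction of \cite{HSZ}, then the dimension is $2-H$, whatever the signs of the $\alpha_m$. It is also $2-H$ if $\alpha_m=2^{-Hm}$ for prime $m$ and $\alpha_m=0$ otherwise. If we keep instead the terms with $m\in\bigcup_i[4^i,2\cdot4^i)$, the dimension drops to $2/(1+H)$. For $\alpha_m=(m+1)^{-2}$, it is $2$.
\end{example}

For a general profile, the terms of the series can cancel, and the dimension can be smaller than $D$. For instance, the series telescopes if $\phi(t)=\psi(t)-a\psi(bt)$ and $\alpha_m=a^m$. The two dimensions nevertheless agree.

\begin{theorem}\label{profile thm}
Let $\phi$ be a $1$-periodic Lipschitz function whose derivative is piecewise H\"older continuous or of bounded variation. Then $f(t)=\sum_m\alpha_m\phi(b^mt)$ satisfies $\dimH\graph f=\dimB\graph f$.
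\end{theorem}

For nonconstant $\phi$, the proof identifies the common value. It is $D$, computed for the convolution of $\{\alpha_m\}$ with a finite sequence that depends only on $\phi$ and $b$.

The flexible class of \cite{Allaart} consists of the functions $\sum_m\alpha_m\sigma_m(t)\varphi(2^mt)$, where $\sigma_m(t)\in\{-1,+1\}$ is constant on dyadic intervals of length $2^{-m}$. The signs have no effect on the $\Phi$-variations computed in \cite{HSZ}. They do affect the Hausdorff dimension.

\begin{proposition}\label{flexible prop}
For every sufficiently large integer $N$, the flexible class contains a function with $\alpha_m=2^{-m/N}$ whose graph has box dimension $2-1/N$ and Hausdorff dimension at most $2-2/N$.
\end{proposition}

\section{Proofs}\label{proofs section}

We begin with Theorem \ref{main thm}. For $\kappa>0$, the set of all $\phi\in\cL$ for which the bracket in \eqref{dominant} is at least $\kappa$ is closed, by Fatou's lemma. A finite sum $F$ as in \eqref{nc} satisfies
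\[
|\wh F(b^m)|\ge|a_m||\wh\phi_m(1)|-\sum_{i<m}|a_i||\wh\phi_i(b^{m-i})|.
\]
Multiplying by $z^m$ and summing gives \eqref{nc} with $\cK=\{1\}$. This proves the last assertion of the theorem.

An \emph{$n$-interval} is an interval $[kb^{-n},(k+1)b^{-n})\subset[0,1)$ with $k\in\bN_0$. Let $f_n$ be the sum of the terms of $f$ with $m<n$. For $n\le n'$, put
\[
\Om_{n,n'}:=r_n+\sum_{n\le m<n'}|\alpha_m|,\qquad\text{so that}\qquad r_{n'}\le\Om_{n,n'}\le\om_n\le\Om_{n,n'}+\om_{n'}.
\]
On an $n$-interval, the oscillation of $f_{n'}$ is at most $\Om_{n,n'}$ and that of $f$ is at most $\om_n$. So $b^n(b^n\om_n+2)$ squares of side $b^{-n}$ cover the graph, and $\dimB\graph f\le D$. Note also that $\om_n\downarrow0$ and $\om_{n+1}\ge\om_n/b$.

It remains to prove $\dimH\graph f\ge D$, and we may assume $D>1$. Fix $0<\eps<\frac14\wedge(D-1)$ and then $K$ with $\kappa(b^{\eps K}-1)\ge8K|\cK|$. Define the set of \emph{growth times} by
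\[
\Gamma:=\{n\in K\bN_0:A_{n+K}\ge b^{\eps K}A_n>0\}.
\]
It is infinite, since otherwise $A_n=O(b^{\eps n})$ and $D\le1+\eps$. The positive constants $c,C$ below may depend on $b$, $\cG$, and $\eps$.

\begin{lemma}\label{osc lemma}
There is $c_0>0$ such that $\osc(f_{n'};I)\ge c_0\Om_{n,n'}$ for all $n<n'$ in $\Gamma$ and all $n$-intervals $I$.
\end{lemma}

\begin{proof}
We first use Riesz products, as in Sidon's theorem on lacunary series, to show that every $F$ as in \eqref{nc} satisfies
\begin{equation}\label{sidon}
\osc F\ge c\sum_m|a_m|.
\end{equation}
Fix $k\in\cK$ and $L\in\bN$, and let $\Lambda$ be a residue class modulo $L$ in $\{0,\dots,\ell-1\}$. Choose $c_m(t)=\cos(2\pi kb^mt+\vartheta_m)$ with $\int_0^1Fc_m=|\wh F(kb^m)|$, and put $R:=\prod_{m\in\Lambda}(1+c_m)\ge0$. A product of distinct $c_m$ with smallest index $m_0$ has no frequency divisible by $b^{m_0+1}$. Hence $\int R=1$, and the factors with $m<j$ can be dropped in $\int\phi_j(b^jt)R(t)\,dt$.

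Let $m_1$ be the first remaining index, if there is one. The function $\phi_j(b^jt)(1+c_{m_1}(t))$ has Lipschitz constant $O(b^{m_1})$. The product of the later factors is a probability density of period $b^{-m_1-L}$. Dropping it thus causes an error $O(b^{-L})$. We also have $\sum_{m\in\Lambda,\,m>m_1}|\int\phi_j(b^jt)c_m(t)\,dt|=O(b^{-L})$. Therefore,
\[
\osc F\ge\int FR=\sum_{m\in\Lambda}|\wh F(kb^m)|+O(b^{-L})\sum_j|a_j| .
\]
Summing over $k$ and $\Lambda$, using \eqref{nc} with $z=1$, and taking $L$ large proves \eqref{sidon}. As a consequence,
\begin{equation}\label{osc one}
\osc(f_{n'};I)\ge c\sum_{n\le m<n'}|\alpha_m|-r_n .
\end{equation}

Next, let $s$ be the left endpoint of $I$ and put $g(y):=b^nf_{n'}(s+b^{-n}y)$. This is the sum of $G_n$, an $A_n$-Lipschitz function, and a function of period $b^{-K}$. By \eqref{window}, $|\int_0^1g'(y)e^{-2\pi i\nu y}dy|\ge7A_n$ for some integer $|\nu|\le C$. Integration by parts gives $\osc(f_{n'};I)\ge cr_n$. Together with \eqref{osc one}, this proves the lemma.
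\end{proof}

Our measure will be built from blocks. For $n<n'$ in $\Gamma$, we call $[n,n']$ a \emph{block with horizontal cost $h\ge0$ and vertical cost $w\ge0$} if every $n$-interval $I$ carries a probability measure $\nu_I$ such that
\begin{align}
\nu_I(I')&\le e^hb^{-(1-\eps)(j-n)}&&\text{for all $j$-intervals $I'$ with $n\le j\le n'$,}\label{B1}\\
\nu_I\big(\dist(f_{n'},J)\le\om_{n'}\big)&\le e^w\,\frac{|J|\vee\om_{n'}}{\om_n}&&\text{for all intervals $J\subset\bR$.}\label{B2}
\end{align}
Condition \eqref{B2} holds with $e^w=6B$ as soon as $B\ge1$ and
\begin{equation}\label{B2'}
\nu_I(f_{n'}\in J)\le B|J|/\Om_{n,n'}\qquad\text{whenever }|J|\ge\om_{n'}.
\end{equation}
Indeed, either $\Om_{n,n'}\ge\om_n/2$, or else $\om_{n'}\ge\om_n/2$ and \eqref{B2} is trivial.

We need three kinds of blocks. The first bridges the stretches on which $A_n$ hardly grows.

\begin{lemma}\label{flat lemma}
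If $n<n'$ are consecutive elements of $\Gamma$, then $[n,n']$ is a block with both costs at most $C$. Moreover,
\begin{equation}\label{B3}
\om_j\le C\big(\om_{n'}+b^{-(1-\eps)(j-n)}\om_n\big)\qquad\text{for }n\le j\le n'.
\end{equation}
\end{lemma}

\begin{proof}
No growth time lies strictly between $n$ and $n'$. So $A_j\le b^{\eps(j-n)}A_{n+K}$ for $n\le j\le n'$. Since $|\alpha_m|\le br_{m+1}$ and $r_{n+K}\le\Om_{n,n'}$, we get
\[
\Om_{j,n'}\le b\sum_{i=j}^{n'}r_i\le Cb^{-(1-\eps)(j-n)}\Om_{n,n'} .
\]
This implies \eqref{B3}. Let $\nu_I$ be the law of $\min\{t\in\bar I:f_{n'}(t)=Y\}$, where $Y$ is uniform on $f_{n'}(\bar I)$. This measure has no atoms. By Lemma \ref{osc lemma}, it satisfies $\nu_I(I')\le\Om_{j,n'}/(c_0\Om_{n,n'})$ and $\nu_I(f_{n'}\in J)\le|J|/(c_0\Om_{n,n'})$.
\end{proof}

The second kind is used where $\om_n$ decreases very slowly. There we can steer the value of $f$ by prescribing a small proportion of the digits.

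\begin{lemma}\label{steering lemma}
Let $M>0$. If $n<n'$ belong to $\Gamma$ and $\om_{n'}\ge e^{-M}\om_n$, then $[n,n']$ is a block. Its horizontal cost is at most a constant $C(M)$, and its vertical cost is at most a constant $C$ that does not depend on $M$.
\end{lemma}

\begin{proof}
Write $\Om:=\Om_{n,n'}$ and $g(y):=f_{n'}(s+b^{-n}y)$, where $s$ is the left endpoint of $I$. We identify $y\in[0,1]$ with a digit sequence $(y_j)_{j\ge1}$ and put $y^{(m)}:=\sum_{j\ge1}y_{m+j}b^{-j}$. Then $g(y)=\sum_{m=0}^{n'-n-1}g_m(y^{(m)})$, where $g_0$ includes $f_n$. The Lipschitz constants $\lambda_m$ of the $g_m$ have sum at most $\Om$. By Lemma \ref{osc lemma}, there are $x,x'$ with $g(x)-g(x')\ge c_0\Om$.

Fix integers $N\ge5/c_0$ and $P\ge N/\eps$. For $0\le i<P$, let $S_i:=\{j\ge1:(j+i)\bmod P<N\}$. Let $Y$ and $Y'$ have the digits of $x$ and $x'$ on $S_i$, and the same i.i.d.~uniform digits elsewhere. For given $m$, let $d$ be maximal such that $m+1,\dots,m+d$ all lie in $S_i$ or all lie outside it. Then
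\[
\big|g_m(Y^{(m)})-g_m(Y'^{(m)})-\mathbf 1_{\{m+1\in S_i\}}\big(g_m(x^{(m)})-g_m(x'^{(m)})\big)\big|\le2\lambda_mb^{-d}.
\]
As $i$ varies, each value of $d$ occurs at most twice. Summing over $m$ and averaging over $i$, we find some $i$ with
\begin{equation}\label{range}
\bE[g(Y)]-\bE[g(Y')]\ge(Nc_0-4)\Om/P\ge\Om/P .
\end{equation}

By periodicity, moving $y$ by $b^{-j}$ changes $g$ by at most $\rho_j:=b^{-n-j}A_{(n+j)\wedge n'}$. We have $\sum_{j\ge1}\rho_j\le\Om$ and $\rho_j\le b\rho_{j+1}$. Put $\gamma:=e^{-2M}/(4b^2)$ and $S:=S_i\cup\{j:\rho_j>\gamma\Om\}$. Then $|S\cap[1,j]|\le\eps j+N+1/\gamma$.

Consider the laws obtained by prescribing the digits in $S$ and leaving the others i.i.d.~uniform. Under each of them, the Efron--Stein inequality bounds the variance of $g$ by
\[
\sum_{j\notin S}(b\rho_j)^2\le b^2\gamma\Om^2\le\om_{n'}^2/4.
\]
The expectations in \eqref{range} are averages of the means of $g$ under these laws. So two of these means differ by at least $\Om/P$.

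The set $S$ is a union of finite maximal runs of consecutive integers. Read the digits in one run as an integer, and let $j$ be the last position of the run. Changing this integer by one changes the mean by at most $\rho_j\le b\rho_{j+1}\le b\gamma\Om\le\om_{n'}$. We can move from one prescription toward any other in such steps, run by run, and the means converge because $g$ is continuous. Hence every point $z$ of some interval of length $\Om/P$ is within $\om_{n'}$ of a mean.

Condition the corresponding law on the event $|g-z|\le2\om_{n'}$, which has probability at least $3/4$. Then average over a grid of at least $\Om/(P\om_{n'})$ points $z$ with spacing $\om_{n'}$. Transported to $I$, the resulting measure satisfies \eqref{B1} with $e^h=2b^{N+1/\gamma}$ and \eqref{B2'} with $B=6P$.
\end{proof}

The third kind comes from Theorem \ref{limit thm}. For $\eta>0$ and $L\in\bN$, call $n\in\Gamma$ \emph{$(\eta,L)$-good} if, for some $1\le\ell\le L$, the interval $[n,n+\ell]$ is a block with both costs at most $\eta\ell$.

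\begin{lemma}\label{good lemma}
For each $\eta>0$ there is $L$ such that every set of $T\ge L$ consecutive integers contains at most $\eta T$ elements of $\Gamma$ that are not $(\eta,L)$-good.
\end{lemma}

\begin{proof}
For any $\xi\in\Xi$ and $\ell\ge1$, define $\wt A_\ell:=1$, $\wt A_m:=(1-|u_m|)\wt A_{m+1}$, and $\wt\alpha_m:=b^{-m}u_m\wt A_{m+1}$ for $0\le m<\ell$. Put $\wt\Om:=\wt A_0+\sum_m|\wt\alpha_m|\ge b^{-\ell}$. The \emph{entropy deficit} is
\[
\Delta_\ell(\xi):=\log(b^\ell\wt\Om)-\inf_{a,\psi}H\Big(a+\wt A_0\psi(U_0)+\sum_{m=0}^{\ell-1}\wt\alpha_m\phi_m(b^mU_0);\,b^{-\ell}\Big),
\]
where $a\in\bR$ and $\psi$ is $1$-Lipschitz with $\psi(0)=0$. A perturbation of size at most $b^{-\ell}$ changes this entropy by at most $\log3$. Hence
\begin{equation}\label{usc}
\Delta_\ell\le\Delta_\ell(\xi)+2\qquad\text{in a neighborhood of $\xi$.}
\end{equation}

Our function $f$ defines an environment $\xi^f$ with the given profiles $\phi_m$ and with $u_m:=b^m\alpha_m/A_{m+1}$. Here $0/0:=0$, and $(u_m,\phi_m):=(0,\phi_0)$ for $m<0$. We first show that if $n$ and $n'=n+\ell$ lie in $\Gamma$, then $[n,n']$ is a block with both costs at most $2\Delta+7$, where $\Delta:=\Delta_\ell(\theta^n\xi^f)\vee0$.

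Let $I$ be an $n$-interval and put $R:=3\Om_{n,n'}/r_{n'}$. Under the uniform law on $I$, the variable $\lfloor f_{n'}/r_{n'}\rfloor$ takes at most $R$ values. By rescaling, their probabilities $p_i$ satisfy $\sum_ip_i\log(Rp_i)\le\Delta+\log3$. The negative terms have sum at least $-1/e$. So the values with $Rp_i>e^{2\Delta+4}$ have total probability at most $1/2$. Conditioning on the remaining values gives \eqref{B1} with $e^h=2$ and \eqref{B2'} with $B=2e^{2\Delta+4}$, as required.

Now attach to $\xi^f$ the marks $\chi_m:=\mathbf 1_\Gamma(m)$. In the compact space $\Xi\times\{0,1\}^\bZ$, let $O_\ell$ be the interior of the set $\{\chi_\ell=1,\ 2(\Delta_\ell\vee0)+7\le\eta\ell\}$. If $n\in\Gamma$ is not $(\eta,L)$-good, then $\theta^n(\xi^f,\chi)$ lies in the closed set
\[
E_L:=\{\chi_0=1\}\setminus\bigcup_{\ell\le L}O_\ell.
\]
Suppose that the lemma fails. For each $L$, there is then an orbit segment of length at least $L$ whose empirical measure gives $E_L$ mass at least $\eta$. A weak limit point of these measures is shift invariant. Since the $E_L$ are closed and decreasing, it gives $E:=\bigcap_LE_L$ mass at least $\eta$. It is also carried by the closed set on which $\chi_0=1$ implies $\prod_{m=0}^{K-1}(1-|u_m|)\le b^{-\eps K}$. Some ergodic component $Q$ is carried by this set and has $Q(E)>0$. The number $q$ defined in \eqref{q def} then lies in $(0,\infty]$.

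We claim that $\Delta_\ell\le o(\ell)$ $Q$-a.s. For $q<1$, this follows from Theorem \ref{limit thm} (b). Indeed, in the notation of Section \ref{limit section}, we have $\wt\alpha_m=\alpha_m/A_\ell$ and $b^\ell\wt\Om\le\om_0/r_\ell$.

For $q\ge1$, fix $\delta\in(0,1)$ and apply the ergodic theorem to a truncation of $-\log_b(1-|u_0|)$ with mean at least $1-\delta$. This gives $\wt A_m\le b^{-(1-\delta)(\ell-m)+o(\ell)}$, uniformly in $0\le m\le\ell$. Hence $b^\ell\wt\Om\le b\sum_{m=0}^\ell b^{\ell-m}\wt A_m\le b^{\delta\ell+o(\ell)}$. Since entropy is nonnegative, the claim follows.

By ergodicity, $\chi_\ell=1$ for infinitely many $\ell$, $Q$-a.s. In view of \eqref{usc}, $Q$-a.e.~point thus lies in some $O_\ell$. This contradicts $Q(E)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
\emph{Step 1: Tiling.} Put $v(n):=-\log\om_n$. Let $C_0>0$ bound both costs in Lemma \ref{flat lemma} and the vertical cost in Lemma \ref{steering lemma}. Define successively
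\[
M:=\frac{2C_0}\eps,\qquad C':=C_0+C(M),\qquad\lambda:=\frac{\eps M}{2C'}\le1,\qquad\eta:=\frac{\eps\lambda}{2+C_0}.
\]
Take $L$ from Lemma \ref{good lemma} and an integer $T\ge L\vee(2C'/\eps)$. Starting at $n_0:=\min\Gamma$, we lay down adjacent blocks in stages. A stage that starts at $n\in\Gamma$ is of one of two types.

Suppose first that $v(n+T)-v(n)\ge\lambda T$. At an $(\eta,L)$-good time we use the corresponding block, and at any other time the block from Lemma \ref{flat lemma}. We stop on reaching a time $\ge n+T$. The good blocks have total length at most $2T$, and there are at most $\eta T$ others. So each of the two total costs is at most $(2+C_0)\eta T=\eps\lambda T$.

Suppose next that $v(n+T)-v(n)<\lambda T$. From the current time $m$, go to the last $m'\in\Gamma$ with $v(m')\le v(m)+M$, using Lemma \ref{steering lemma} if $m'>m$. Then go to the next element of $\Gamma$, using Lemma \ref{flat lemma}. Repeat this round until it ends at a time $\ge n+T$. Each round increases $v$ by more than $M$ and has vertical cost at most $2C_0=\eps M$. There are at most $\lambda T/M+1$ rounds, so the total horizontal cost is at most $C'(\lambda T/M+1)\le\eps T$.

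In both cases, the horizontal cost of a stage is at most $\eps$ times its length, and its vertical cost is at most $\eps$ times the increase of $v$. Both costs are also bounded by a constant. Denote the blocks by $[n_i,n_{i+1}]$ and their costs by $h_i,w_i$. From now on, $C$ may also depend on $f$. We obtain
\begin{equation}\label{costs}
\sum_{i\le k}h_i\le\eps n_k+C\qquad\text{and}\qquad\sum_{i\le k}w_i\le\eps v(n_k)+C\qquad\text{for all }k.
\end{equation}
Moreover, all blocks satisfy \eqref{B3}, because those not taken from Lemma \ref{flat lemma} have $\om_n\le(b^L\vee e^M)\om_{n'}$.

\emph{Step 2: Mass distribution.} Fix an $n_0$-interval $I_0$. Given the $n_i$-interval $I_i$, choose an $n_{i+1}$-interval $I_{i+1}\subset I_i$ with probability $\nu_{I_i}(I_{i+1})$. Let $\mu$ be the law of the limit point. By \eqref{B1} and \eqref{costs}, $\mu$ has no atoms and gives each $n_k$-interval mass at most $Ce^{\eps n_k}b^{-(1-\eps)n_k}$.

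Let $j$ be large and put $\delta:=b^{-j}$. Then $\om_j\ge\delta^{2-D+\eps}\ge\delta$. Let $I'$ be a $j$-interval and $J$ an interval of length $\delta$. Choose $a$ with $n_a\le j<n_{a+1}$, and let $k\ge a$ be maximal with $\om_{n_k}\ge\delta$. Let $E_i$ be the event that $f(\bar I_i)$ meets $J$. On $E_{i+1}$, we have $\dist(f_{n_{i+1}},J)\le\om_{n_{i+1}}$ throughout $I_{i+1}$. By \eqref{B2}, the conditional probability of $E_{i+1}$ given $I_i$ is therefore at most $e^{w_i}(\delta\vee\om_{n_{i+1}})/\om_{n_i}$.

For the block containing $j$, we use both \eqref{B1} and \eqref{B2}. The conditional probability of $\{I_{a+1}\subset I'\}\cap E_{a+1}$ given $I_a$ is at most
\[
C\Big(b^{-(1-\eps)(j-n_a)}\wedge\frac{\delta\vee\om_{n_{a+1}}}{\om_{n_a}}\Big)\le Cb^{-(1-\eps)(j-n_a)}\,\frac{\delta\vee\om_{n_{a+1}}}{\om_j},
\]
where the inequality follows from \eqref{B3}. We multiply this by the bounds for $i=a+1,\dots,k$ and by the mass of the $n_a$-interval containing $I'$. The product telescopes. Using \eqref{costs} and $e\le b^2$, we get
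\[
\mu\big(I'\cap f^{-1}(J)\big)\le Ce^{\eps j}\,\delta^{1-\eps}\,\om_{n_k}^{-\eps}\,\frac\delta{\om_j}\le C\,\frac{\delta^{2-4\eps}}{\om_j}\le C\delta^{D-5\eps}.
\]
The mass distribution principle, applied to the lift of $\mu$ to the graph, gives $\dimH\graph f\ge D-5\eps$. Sending $\eps\downarrow0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{variation cor}]
(a) We have $s_n\le A_n\le\sqrt n\,s_n$ and $|\alpha_m|\le2^{-m}s_{m+1}$. Since $\om_n$ is bounded, this gives $\om_n=2^{-(1-q)n+o(n)}$, also when $q=1$.

(b) As observed in \cite[proof of Proposition 3.1]{HSZ}, the dyadic increments of $f$ are distributed like $2^{-n}\sum_{m<n}\pm2^m\alpha_m$ with independent symmetric signs. By Khintchine's inequality, the sum of their absolute $r^{\text{th}}$ powers is comparable to $2^{n(1-r)}s_n^r$ for each $r>0$. For $0<\delta<1$ and small $x$, we have $x^{p+\delta}\le\Phi(x)\le x^{p-\delta}$. So $2^{n(1-r)}s_n^r$ is bounded above for $r=p+\delta$ and eventually bounded away from zero for $r=p-\delta$. Thus (a) applies with $q=1-1/p$.
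\end{proof}

\begin{proof}[Proof of Theorem \ref{profile thm}]
We may assume that $\phi$ has mean zero and is not identically zero. Define $P\phi(t):=\frac1b\sum_{j=0}^{b-1}\phi((t+j)/b)$, so that $\wh{P\phi}(k)=\wh\phi(bk)$. We have $(P^i\phi)'=b^{-i}P^i(\phi')$ almost everywhere, and $P^i(\phi')$ is a Riemann sum for $\int_0^1\phi'=0$. By our hypothesis, there is $\eta>0$ such that
\begin{equation}\label{transfer}
\text{the Lipschitz constant of $P^i\phi$ is }O(b^{-(1+\eta)i}).
\end{equation}
For $k\notin b\bZ$, the series $S_k^\phi(z):=\sum_{j\ge0}\wh\phi(kb^j)z^j$ is therefore holomorphic in $|z|<b^{1+\eta}$. Such series also detect cancellation for geometric amplitudes; see \cite[Section 2]{Liu} and the references given there.

Suppose that all $S_k^\phi$ vanish at some $z_0$ with $|z_0|\le b$. The complex-valued function $\psi:=\sum_{i\ge0}z_0^iP^{i+1}\phi$ is Lipschitz, has mean zero, and satisfies \eqref{transfer}. Moreover, $S_k^\psi(z)=S_k^\phi(z)/(z-z_0)$, which means that $\phi(t)=\psi(bt)-z_0\psi(t)$.

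Some $S_k^\phi$ is not identically zero, so this step can be repeated only finitely often. We arrive at $\phi(t)=\sum_{j=0}^dc_j\psi(b^jt)$, where the $S_k^\psi$ have no common zero in $|z|\le b$. Here $\sum_jc_jz^j$ is the monic polynomial whose roots are the common zeros of the $S_k^\phi$ in that disc, with multiplicity. Since $S_{-k}^\phi(z)=\overline{S_k^\phi(\bar z)}$, the $c_j$ and $\psi$ are real. Thus
\[
f(t)=\sum_m\alpha_m'\psi(b^mt),\qquad\text{where}\qquad\alpha'_m:=\sum_{j=0}^{d\wedge m}c_j\alpha_{m-j}.
\]

It remains to verify \eqref{nc} for $\psi$. By compactness, finitely many $S_k^\psi$, $k\in\cK$, have no common zero in some open disc centered at $0$ of radius greater than $b$. Every finitely generated ideal of holomorphic functions on a disc is principal \cite[Theorem 15.15]{Rudin}. Hence $\sum_{k\in\cK}B_kS_k^\psi=1$ for suitable holomorphic functions $B_k$ on that disc. For a finite sum $F(t)=\sum_ma_m\psi(b^mt)$, we have $\sum_m\wh F(kb^m)z^m=S_k^\psi(z)\sum_ma_mz^m$. Therefore,
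\[
\sum_ma_mz^m=\sum_{k\in\cK}B_k(z)\sum_m\wh F(kb^m)z^m .
\]
The Taylor series of each $B_k$ converges absolutely at $z=b$. Comparing the coefficients with $m<\ell$ thus gives \eqref{nc}. After normalizing $\psi$, Theorem \ref{main thm} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flexible prop}]
Here $C$ denotes absolute constants, $N\ge4$, and $t$ is uniform on $[0,1)$. For any choice of signs, the oscillation of $f$ on a dyadic $n$-interval lies between $\alpha_n/2$ and $CN\alpha_n$. The lower bound follows by comparing the midpoint with the endpoints. So the box dimension is $2-1/N$.

The partial sum $f_n$ is affine on the $n$-interval containing $t$. Let $M_n$ be its value at the midpoint and $\delta_n$ its increment. Then $|\delta_n|\le2\alpha_n$ and
\[
M_{n+1}=M_n+\sigma_n\alpha_n/4\pm\delta_n/4,
\]
where the last sign is given by the next binary digit of $t$.

We define the signs recursively. Let $y_j$ be a point of $(N2^{-j}/8)\bZ$ nearest to $M_{jN}$. Choose $\sigma_n$ for $jN\le n<(j+1)N$, depending only on the $jN$-interval, such that
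\[
\Big|M_{jN}+\sum_{n=jN}^{(j+1)N-1}\sigma_n\alpha_n/4-y_j\Big|\le2^{-j}.
\]
This is possible because these $\alpha_n$ lie in $[2^{-j-1},2^{-j}]$. Given the first $jN$ digits, $M_{(j+1)N}-y_j$ then has second moment at most $CN4^{-j}$. The lattices are nested, so Chebyshev's inequality shows that $y_{j+1}\ne y_j$ with conditional probability at most $C/N$. In any case, $|f(t)-y_j|\le CN2^{-j}$, and there are at most $C$ possible values of $y_{j+1}$ for a given $y_j$.

Choose an absolute constant $\vartheta>0$ such that $\sum_{i\le\vartheta j}\binom jiC^i\le2^{j/2}$ for all $j$. Let $E_j$ be the set of $t$ for which $y_0,\dots,y_j$ changes value at most $\vartheta j$ times. On $E_j$, the variable $y_j$ takes at most $2^{j/2}$ values. So $CN2^{3j/2}$ squares of side $2^{-j}$ cover the graph over $E_j$, and the graph over $\limsup_jE_j$ has Hausdorff dimension at most $3/2$.

The complement of $E_j$ is a union of $jN$-intervals. For large $N$, its measure is at most $2^j(C/N)^{\vartheta j}\le2^{-j}$. The graph over it is thus covered by $CN2^{2jN-2j}$ squares of side $2^{-jN}$. Hence the rest of the graph has Hausdorff dimension at most $2-2/N$.
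\end{proof}

\begin{thebibliography}{99}

\bibitem{Allaart} P.~C. Allaart. On a flexible class of continuous functions with uniform local structure. \emph{J. Math. Soc. Japan}, 61:237--262, 2009.

\bibitem{AK} P.~C. Allaart and K.~Kawamura. The Takagi function: a survey. \emph{Real Anal. Exchange}, 37:1--54, 2011.

\bibitem{Baranski} K.~Bara\'nski. On the dimension of graphs of Weierstrass-type functions with rapidly growing frequencies. \emph{Nonlinearity}, 25:193--209, 2012.

\bibitem{BHR} B.~B\'ar\'any, M.~Hochman, and A.~Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.}, 216:601--659, 2019.

\bibitem{BU} A.~S. Besicovitch and H.~D. Ursell. Sets of fractional dimensions (V): On dimensional numbers of some continuous curves. \emph{J. London Math. Soc.}, 12:18--25, 1937.

\bibitem{ContPerkowski} R.~Cont and N.~Perkowski. Pathwise integration and change of variable formulas for continuous paths with arbitrary regularity. \emph{Trans. Amer. Math. Soc. Ser. B}, 6:161--186, 2019.

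\bibitem{Foellmer} H.~F\"ollmer. Calcul d'It\^o sans probabilit\'es. In \emph{S\'eminaire de Probabilit\'es XV}, Lecture Notes in Math.~850, pages 143--150. Springer, 1981.

\bibitem{HSZ} X.~Han, A.~Schied, and Z.~Zhang. A limit theorem for Bernoulli convolutions and the $\Phi$-variation of functions in the Takagi class. arXiv:2102.02745, 2021.

\bibitem{HataYamaguti} M.~Hata and M.~Yamaguti. The Takagi function and its generalization. \emph{Japan J. Appl. Math.}, 1:183--199, 1984.

\bibitem{Hochman} M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.}, 180:773--822, 2014.

\bibitem{HochmanShmerkin} M.~Hochman and P.~Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.}, 175:1001--1059, 2012.

\bibitem{KW} Y.~Katznelson and B.~Weiss. A simple proof of some ergodic theorems. \emph{Israel J. Math.}, 42:291--296, 1982.

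\bibitem{Kittle} S.~Kittle. Absolutely continuous self-similar measures with exponential separation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 57, 2024.

\bibitem{KK} S.~Kittle and C.~Kogler. The exact overlaps conjecture for self-similar measures on the real line. arXiv:2610.10511, 2026.

\bibitem{Ledrappier} F.~Ledrappier. On the dimension of some graphs. \emph{Contemp. Math.}, 135:285--293, 1992.

\bibitem{Liu} P.~Liu. Hausdorff dimension of graphs of Weierstrass-type functions. arXiv:2612.15169, 2026.

\bibitem{RenShen} H.~Ren and W.~Shen. A dichotomy for the Weierstrass-type functions. \emph{Invent. Math.}, 226:1057--1100, 2021.

\bibitem{Rudin} W.~Rudin. \emph{Real and complex analysis}. McGraw-Hill, third edition, 1987.

\bibitem{Shen} W.~Shen. Hausdorff dimension of the graphs of the classical Weierstrass functions. \emph{Math. Z.}, 289:223--266, 2018.

\bibitem{Stam} A.~J. Stam. Some inequalities satisfied by the quantities of information of Fisher and Shannon. \emph{Information and Control}, 2:101--112, 1959.

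\end{thebibliography}
\end{document}
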